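\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{{\mathbf C}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\CP}{{\mathbf P}^1}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\MM}{{\mathfrak M}}
\newcommand{\Mod}{{\mathcal M}}
\newcommand{\Modt}{\widehat{\mathcal M}}
\newcommand{\Nahm}{{\mathcal N}}
\newcommand{\ot}{\widehat\omega}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\sP}{{\mathtt P}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
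\newtheorem{assn}{Condition}

\title[Exceptional Nahm Transform]{Nahm Transform for Higgs bundles with exceptional structure group on $\CP$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Nahm transforms for meromorphic Higgs bundles on $\CP$ with structure groups $E_6$, $E_7$ and $E_8$, and prove that they are hyper-K\"ahler isometries of moduli spaces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Nahm transform takes a meromorphic Higgs bundle on the projective line to a second one, usually of another rank. The poles of either Higgs field become the eigenvalues at infinity of the other. The transform was constructed by analysis in \cite{Sz}. Aker and Szab\'o \cite{AS} described it algebraically, by placing the eigensheaf of the Higgs field on a surface with two rulings, and showed that it is a hyper-K\"ahler isometry. Thus one hyper-K\"ahler manifold can be a Hitchin moduli space in several ways, and the classification of these manifolds \cite{Bo} depends on finding all such coincidences. The usual mechanisms, among them Harnad duality \cite{Ha} and middle convolution, are forms of the Fourier--Laplace transform. A recent account is \cite{Dou}.

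These mechanisms are linear, and applying one of them to a representation of $E_8$ loses the structure group. The question treated here is whether Higgs bundles with exceptional structure group have a Nahm transform at all. We show that they do, for a list of singularity types. We obtain isometries from $E_8$ moduli spaces to moduli spaces for $E_7$, $E_6$, $D_6$, $D_4$ and $A_2$, and similar isometries starting from $E_7$ and $E_6$. We also obtain a transform of $82$-dimensional $E_8$ moduli spaces which exchanges five simple poles with the leading term at infinity, as the classical transform does. The construction has three steps:
\begin{enumerate}
\item Replace the spectral curve by an affine Calabi--Yau threefold, fibered over the line in deformations of a Du Val singularity.
\item Recover a dense open part of the moduli space from the periods of this threefold.
\item Read the same threefold through a second fibration.
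\end{enumerate}
There is no Dirac operator behind this construction, so the usual proof that Nahm transform is an isometry is not available. We show instead that Aubin's functional, which compares the two metrics along the Hitchin fibers, is a plurisubharmonic function on the Hitchin base. It grows too slowly to be non-constant, and this forces the metrics to agree.

The relation between Hitchin systems and Calabi--Yau threefolds is due to Diaconescu, Donagi and Pantev \cite{DDP} for Higgs fields without poles. See \cite{CD} for an earlier form in type $E_8$, and \cite{LL} for meromorphic fields in type $A$. The isometries with a single pole confirm a prediction from physics. Cecotti, Neitzke and Vafa \cite{CNV} identified Argyres--Douglas theories which come from the same threefold singularity, and Wang and Xie \cite{WX} attached irregular Hitchin systems to these theories. Xie \cite{Xie} has recently tested consequences of such identifications by counting fixed loci in affine Springer fibers. Algebraic moduli spaces close to ours are constructed in \cite{BBMY}. The two fibrations of the threefold used for five poles resemble those in the heterotic--heterotic duality of \cite{MV}. To our knowledge none of the exceptional isometries had been proved, and the transform with five poles had not been predicted.

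We do not obtain a transform for arbitrary singularities: for an exceptional group, the existence of a second fibration is a strong restriction.

\section{Outline of the Paper}

\subsection{Notation}\label{ssec:notation}
The group $G$ is simple, simply connected and simply laced, of rank $r\geq2$. Denote
\begin{itemize}
\item its Lie algebra, Weyl group and Coxeter number by $\g$, $W$ and $h$,
\item its root lattice by $\Lambda$, and $\Lambda\otimes\C$ by $\ft$,
\item the adjoint quotient by $\chi=(\chi_1,\dots,\chi_r):\g\to\ft/W$, and the degree of $\chi_i$ by $d_i$.
\end{itemize}
The invariant form is normalized so that roots have square $2$. This fixes the scale of all metrics.

We write a Higgs field on the $w$-line as $\theta\,dw$. Its {\em eigenvalue} is the multivalued function $\lambda(w)\in\ft$ with $\chi(\lambda)=\chi(\theta)$. We say that $\lambda$ has {\em order} $\nu>-1$ if $w^{-\nu}\lambda$ tends to a regular element of $\ft$ as $w\to\infty$. Its {\em polar part} consists of the terms of its Puiseux expansion at $\infty$ with exponent at least $-1$. The polar part is {\em elliptic} if none of the numbers $\nu(d_i-1)$ is an integer. By Springer's theory of regular elements, this means that the monodromy of $\lambda$ at $\infty$ fixes no non-zero vector of $\ft$.

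Let $F(x,y,z,w)$ be a weighted homogeneous polynomial of degree $1$ with an isolated singularity, and with weights $q_x,q_y,q_z,q_w\in(0,\frac12]$. Put $d=q_x+q_y+q_z+q_w-1$.

\begin{assn}\label{c:F}
The Jacobian ring of $F$ vanishes in degree $1-d$, and every weight smaller than $\frac12$ is smaller than $1-d$.
\end{assn}

We call $w$ a {\em Du Val coordinate of type $G$} if $F|_{w=0}$ defines the Du Val singularity of type $G$. Let $\tau$ be any polynomial whose monomials have degree less than $1$. The periods of the surfaces $\{F+\tau=0,\ w=\mathrm{const}\}$ form a function $\lambda(w)\in\ft$. Under Condition \ref{c:F} it has an elliptic polar part of order $\nu=1/(hq_w)$. Denote by $\Mod(F+\tau,w)$ the moduli space of $G$-Higgs bundles with this polar part and no pole at finite distance (Definition \ref{def:higgs}).

\subsection{Results}

\begin{thm}\label{thm:one}
Let $F$ satisfy Condition \ref{c:F}, and let $w$ and $y$ be Du Val coordinates of types $G$ and $\widehat G$. For every $\tau$ there is an algebraic isomorphism
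$$\Nahm:\Mod(F+\tau,w)\longrightarrow\Mod(F+\tau,y)$$
which preserves the Hitchin fibrations and is a hyper-K\"ahler isometry.
\end{thm}

The theorem applies in the following cases with an exceptional group. Here $p_k$ is a binary form of degree $k$, with simple roots and prime to $yw$.
$$
\renewcommand{\arraystretch}{1.15}
\begin{array}{l|cc|cc|c}
F-z^2 & G&\nu&\widehat G&\widehat\nu&\dim_\C\Mod\\ \hline
x^3+y^4+w^2&E_6&1/6&A_2&4/3&6\\
y^3+x^4+xw^2&E_6&2/9&D_5&3/8&10\\
x^3+p_4(y,w)&E_6&1/3&E_6&1/3&18\\
x^3+xy^3+w^3&E_7&1/6&D_4&3/4&14\\
x^3+y^5+w^2&E_8&1/15&A_2&5/3&8\\
y^3+x^5+xw^2&E_8&1/12&D_6&3/10&12\\
x^3+y^5+w^3&E_8&1/10&D_4&5/6&16\\
x^3+y^5+w^4&E_8&2/15&E_6&5/12&24\\
x^3+y^5+xw^3&E_8&3/20&E_7&5/18&28\\
x^3+p_5(y,w)&E_8&1/6&E_8&1/6&32
\end{array}
$$
It also applies to infinite series of classical type, such as $x^2+z^2+y^k+w^l$ with $k,l\geq3$ coprime.

Now let $G=E_8$, and let $P,Q$ be monic quintics with simple roots. Let $\lambda_Q\in\ft$ be the period point of the surface $z^2=x^3+Q(y)$. Consider Higgs bundles with polar part $w^{-5/6}\lambda_Q$ and with simple poles at the roots of $P$, the residues lying in the minimal nilpotent orbit. Denote by $\Mod(P,Q)$ the main component of their moduli space (Definition \ref{def:main}). It has dimension $82$.

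\begin{thm}\label{thm:five}
There is a birational map
$$\Nahm:\Mod(P,Q)\dashrightarrow\Mod(Q,P)$$
over a common Hitchin base $\C^{41}$. Over the complement of ten linear subspaces of codimension two, it is an isomorphism and a hyper-K\"ahler isometry. It extends to an isometry of the metric completions.
\end{thm}

After rotating the complex structure, the two theorems give symplectic biholomorphisms between moduli spaces of irregular connections. We do not prove that these are algebraic. Theorem \ref{thm:one} also has a local consequence. For a Du Val coordinate $w$, let $\gamma_w\in\g[w]$ be an element whose eigenvalue is the period function of $F=0$. It is homogeneous, with all root valuations equal to $\nu$.

\begin{cor}\label{cor:springer}
In the situation of Theorem \ref{thm:one}, the affine Springer fibers of $\gamma_w$ and $\gamma_y$ in the affine Grassmannians of $G$ and $\widehat G$ are homeomorphic.
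\end{cor}

In Section \ref{sec:overview}, we define the moduli spaces and recall the properties of their metrics. In Section \ref{sec:basic}, we collect facts on Du Val singularities and on local normal forms of Higgs fields.

In Section \ref{sec:threefolds}, we introduce {\em spectral threefolds}, and state the conditions on a family of threefolds under which the transform is defined. In Section \ref{sec:transform}, we construct the transform and show that it is an isomorphism in codimension one.

In Section \ref{sec:examples}, we check the conditions for the two families above. In Section \ref{sec:moduli}, we prove that the transform is an isometry (Theorem \ref{thm:main}) and deduce the results just stated.

\section{An Overview of the Moduli Spaces}\label{sec:overview}

\subsection{Higgs bundles}
Fix an elliptic polar part of order $\nu$ and a finite set $\sP\subset\C$. Choose the $\chi_i$ so that the Kostant section is $\kappa(c)=e_-+\sum c_ie_i$. Here $e_-$ and $e_i$ have weights $-1$ and $d_i-1$ for the half-sum $\rho^\vee$ of the positive coroots. Choose $m$ so that $m\nu$ is an even integer, and regard $\CP$ as an orbifold with a $\mu_m$-point at $\infty$ and local coordinate $s=w^{-1/m}$.

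Let $c(w)\in\ft/W$ have the given polar part. Conjugation by $\rho^\vee(s^{m\nu})$ turns $\kappa(c(w))$ into $w^\nu(\psi+O(s))$, where $\psi$ is a regular semisimple element of the Kostant slice. This gauge extends the trivial bundle over $s=0$, and a generator of $\mu_m$ acts on the fiber there by an element $g_\infty$ of the one-parameter subgroup $2\rho^\vee$. The pair $(\psi,g_\infty)$ does not depend on $c$.

\begin{defn}\label{def:higgs}
A {\em Higgs bundle} consists of a $G$-bundle $\E$ on the orbifold, a meromorphic section $\theta$ of $\ad\E$, and a trivialization of $\E$ at $s=0$, such that
\begin{itemize}
\item at finite distance $\theta$ has only simple poles, at the points of $\sP$, with residues in the minimal nilpotent orbit,
\item $w^{-\nu}\theta$ is holomorphic at $s=0$, and the eigenvalue of $\theta$ has the given polar part,
\item in the trivialization, the value of $w^{-\nu}\theta$ is $\psi$ and the generator of $\mu_m$ acts by $g_\infty$.
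\end{itemize}
Denote the moduli space by $\MM$. The {\em Hitchin map} sends $(\E,\theta)$ to $\chi(\theta)$.
\end{defn}

By ellipticity there are only finitely many choices of trivialization, and the centralizer of $\theta$ is an anisotropic torus over $\C((1/w))$. In particular $\theta$ preserves no reduction to a proper parabolic subgroup.

\begin{lem}\label{lem:proper}
$\MM$ is a smooth algebraic space of finite type and of pure dimension. The Hitchin map is proper over the set of those $c(w)$ which have a pole at every point of $\sP$.
\end{lem}

\begin{proof}
An automorphism has constant characteristic polynomial and equals $1$ at $s=0$. It lies generically in a torus, so it is the identity. Deformations are governed by the complex
\begin{equation}\label{eq:complex}
\ad\E\xrightarrow{\ [\theta\,dw,\ \cdot\ ]\ }\ad\E\otimes K+[\theta\,dw,\ad\E],
\end{equation}
which is quasi-isomorphic to its Serre dual (compare \cite{Ma}). An element of $\mathbf H^0$ vanishes at $s=0$ by ellipticity, so it is zero by the same argument. Hence $\mathbf H^2=0$ and $\MM$ is smooth. By Riemann--Roch its dimension depends only on the local data.

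The rest is the argument of Faltings \cite[Theorem II.4]{Fa}. Allow the residues to vanish; it suffices to prove that the Hitchin map is then proper. The Higgs bundle $\ad\E$ is semistable, since its Harder--Narasimhan filtration would otherwise give an invariant parabolic reduction. So our objects form a bounded family \cite{Ni}.

Let $A$ be a discrete valuation ring with residue field $\C$ and fraction field $k$. Consider a Higgs bundle over $k$ whose invariants $c$ are defined over $A$. Let $A'$ be the local ring of $\CP_A$ at the generic point of the special fiber. Since the polar part is fixed, the centralizer of $\kappa(c)$ is a torus over $A'$ with anisotropic special fiber.

By Steinberg's theorem, after a finite extension of $k$, our object is isomorphic over $k(w)$ to the trivial bundle with field $\kappa(c)$. This extends it over $A'$, and so over $\CP_A$ minus finitely many points. On a regular surface, bundles and their sections extend uniquely over such points. The trivialization extends because the $G$-orbit of $(\psi,g_\infty)$ is closed and has finite stabilizer.

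Two extensions over $A'$ differ by a Galois-invariant cocharacter of the special fiber of the torus. This cocharacter is zero, so the extension is unique.
\end{proof}

\subsection{The metric}\label{ssec:metric}
We use the wild non-abelian Hodge theory of Biquard and Boalch \cite[Theorems 0.1 and 0.2, Section 5]{BB}, with all parabolic weights zero. For nilpotent residues it rests on the analysis in \cite{Bi}.

Translate $w$ so that $0\notin\sP$, and pull $\ad\E$ back to the $s$-line. It is polystable, because $(\E,\theta)$ has no invariant parabolic reduction, and its polar part at $s=0$ is semisimple. So \cite{BB} applies to it. We restrict that construction to the configurations $(A,\theta)$ which are $\mu_m$-invariant and preserve the Lie bracket. They form a quaternionic affine subspace $\A$, and the quotient is smooth because $\mathbf H^0$ of (\ref{eq:complex}) vanishes. See also \cite[Theorem 5.3]{HS} for principal bundles. The facts we need are the following. All integrals are taken over the $w$-line.
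\begin{enumerate}
\item[(M1)] $\MM$ is hyper-K\"ahler. Write tangent vectors as Dolbeault cocycles $(a,\varphi)$ of (\ref{eq:complex}). The holomorphic symplectic form $\Omega$ is a universal multiple of $\int(\varphi\wedge a')-(\varphi'\wedge a)$. The norm of a tangent vector is the least $L^2$ norm of a cocycle representing it, computed with the harmonic metric.
\item[(M2)] The space $\A$ is preserved by changes supported away from the poles. A configuration in $\A$ which defines a point of $\MM$ is moved to a solution of Hitchin's equations by a unique positive gauge transformation $e^S$, which depends smoothly on the configuration. The K\"ahler form $\omega$ of $\MM$ is induced by the constant, gauge invariant $L^2$ K\"ahler form $\omega_\A$.
\end{enumerate}
Here and below, {\em universal} means independent of the group and of the singularity data.

\subsection{Automorphism $\iota$}
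There is an involution $\sigma$ of $G$ which fixes $\rho^\vee$ and acts by $-1$ on $e_-$ and on all $e_i$ \cite[Section 6]{Hi}. The map $-\sigma$ fixes the Kostant slice pointwise. So it preserves the $\chi_i$, and it fixes their gradients along the slice. These gradients span the centralizers. Hence $\sigma$ inverts the centralizer of each regular semisimple element of the slice.

Put $\iota(\E,\theta)=(\sigma_*\E,-\sigma\theta)$. This is a holomorphic involution of $\MM$ which preserves the Hitchin map, and
$$\iota^*\omega=\omega,\qquad\iota^*\Omega=-\Omega .$$

\section{Basic Material}\label{sec:basic}

\subsection{Periods}\label{ssec:periods}
Let $F_0(x,y,z)$ be a weighted homogeneous equation of degree $1$ of the Du Val singularity of type $G$. For a polynomial $\varrho$ of lower degree let $Y_\varrho=\{F_0+\varrho=0\}$, endowed with the residue of $dx\,dy\,dz/(F_0+\varrho)$. This $2$-form has weight $1/h$.

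If $Y_\varrho$ is smooth, it is a Milnor fiber and $H_2(Y_\varrho,\Z)=\Lambda$, with the negative of the root form. The periods then give a point $\chi(\varrho)\in\ft/W$. We use the following results of Brieskorn, Slodowy and Looijenga \cite{Sl,Lo}.

The map $\varrho\mapsto\chi(\varrho)$ is polynomial, and $\chi_i$ has weight $d_i/h$. It restricts to an isomorphism from any graded complement of the Jacobian ideal onto $\ft/W$. The surfaces $Y_\varrho$, with their forms, are pulled back from the resulting versal family over $\ft/W$. The singular fibers of this family lie over the discriminant, and its monodromy group is $W$.

\begin{lem}\label{lem:morse}
Let $H$ be a polynomial, and let $\ell$ range over the affine linear functions. Outside a subset of codimension two, $\{H+\ell=0\}$ is smooth or has a single node. The same holds if $\ell$ is not allowed to involve a set of variables in which $H$ is a constant non-degenerate quadratic form plus terms of degree at most one.
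\end{lem}

\begin{proof}
The second statement reduces to the first by completing squares. For each linear part of $\ell$ there are finitely many critical values. For a general linear part the critical points are non-degenerate, by Sard's theorem. Their values are distinct, because the derivative of a critical value with respect to the linear part is the critical point.
\end{proof}

\subsection{Local normal forms}
Fix a root $\alpha$. For $G=E_8$, the roots orthogonal to $\alpha$ form a system of type $E_7$. At a point $p\in\sP$, with $u=w-p$, we shall meet eigenvalues of the form
\begin{equation}\label{eq:pole}
\lambda=u^{-1/2}a(u)\,\alpha+\lambda'(u).
\end{equation}
Here $a$ and $\lambda'$ are holomorphic, $a(0)\neq0$, $\lambda'$ is orthogonal to $\alpha$, and $\lambda'(0)$ is regular for $E_7$.

Given $\lambda$, let $\Sigma$ be the smooth $W$-cover on which it is single valued. Let $\LL$ be the sheaf, on the $w$-line, of $W$-equivariant holomorphic maps from $\Sigma$ to $\ft$.

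\begin{lem}\label{lem:local}
Consider a germ $\lambda$ of one of the following kinds:
\begin{enumerate}
\item at a point of $\C\setminus\sP$, with discriminant vanishing to order at most one,
\item at $\infty$, with the given polar part,
\item at a point of $\sP$, of the form (\ref{eq:pole}).
\end{enumerate}
Then there is a germ of Higgs bundle with eigenvalue $\lambda$, unique up to isomorphism. Its automorphisms are the exponentials of the sections of $\LL$. The complex (\ref{eq:complex}) has kernel $\LL$ and torsion-free cokernel.
\end{lem}

\begin{proof}
The Levi subgroup $L$ with roots $\pm\alpha$ has simply connected derived group. Its center is connected, since $r\geq2$. So $L$ is the product of $GL_2$ and a torus.

(1) If the discriminant does not vanish, the statements are clear. Otherwise $\theta$ can be conjugated into the Lie algebra of $L$, and the determinant of its $\mathfrak{sl}_2$ component has a simple zero. So $\theta$ is regular. This gives uniqueness, and shows that $\ad\theta$ has constant rank. In $GL_2$ the automorphisms are the units of $\C\{\sqrt u\}$, where $u$ is a local coordinate, and this gives the remaining statement.

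(2) The field $w^{-\nu}\theta$ is regular semisimple at $s=0$. It can be conjugated into the centralizer of $\psi$ by an equivariant gauge transformation equal to $1$ at $s=0$. An automorphism is then an equivariant map to a torus with value $1$ at $s=0$. By ellipticity, these are exactly the exponentials of the equivariant maps to its Lie algebra. The cokernel consists of the equivariant holomorphic $1$-forms with values in that Lie algebra.

(3) We may assume that $\theta=e_\alpha/u+O(1)$. Since $(\theta,\theta)=(\lambda,\lambda)$ has a pole, the coefficient $c$ of $e_{-\alpha}$ in the constant term is not zero. Grade $\g=\g_{-2}\oplus\dots\oplus\g_2$ by the coroot of $\alpha$, and give $u$ degree $4$. The part of $\theta$ of lowest degree is the semisimple element $\theta_0=e_\alpha/u+c\,e_{-\alpha}$, of degree $-2$.

Conjugating successively by exponentials of elements of degree $1,2,\dots$, we remove all components of $\theta$ in the image of $\ad\theta_0$. These elements lie in $\g[[u]]$. The kernel of $\ad\theta_0$ is $\C((u))\theta_0\oplus\mathfrak e_7((u))$. After a further conjugation by $E_7[[u]]$ and by the maximal torus we reach
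$$\theta=a(u)(e_\alpha/u+e_{-\alpha})+\lambda'(u).$$
The conjugation may be taken convergent, by Artin approximation. This proves existence and uniqueness.

The automorphisms are the maps to $L$ which commute with the regular element $e_\alpha+ue_{-\alpha}$, as in (1). On $\g_1\oplus\g_{-1}$ and on the root spaces of $\mathfrak e_7$, the operator $\ad\theta$ has a holomorphic inverse. On the Lie algebra of $L$, the operator $\ad(u\theta)$ has constant rank. Hence the cokernel is torsion-free.
\end{proof}

\section{Spectral Threefolds}\label{sec:threefolds}

Let $H$ be a polynomial in $x,y,z,w$, and let $B$ be a vector space of polynomials of finite dimension $n$. For $b\in B$ consider
$$X_b=\{H+b=0\}\subset\C^4,$$
endowed with the residue of $dx\,dy\,dz\,dw/(H+b)$. When $X_b$ is smooth, let $\Gamma_b$ be the quotient of $H_3(X_b,\Z)$ by the radical of the intersection form. We denote by $B^\circ$ a dense Zariski open subset of $B$, which we shrink when necessary. The $\Gamma_b$ form a local system $\Gamma$ on $B^\circ$.

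Let $\sP\subset\C$ be a finite set, empty unless $G=E_8$. Suppose that for $w\notin\sP$ the fibers $X_{b,w}$ of $X_b$, with their $2$-forms, are identified with surfaces $Y_\varrho$ of type $G$, where $\varrho$ is a regular function of $(b,w)$. Denote their period function by $\lambda_b(w)$, and put $c_b=\chi(\lambda_b)$. We call the $X_b$ {\em spectral threefolds of type $G$ over the $w$-line} if the following holds.

\begin{assn}\label{c:fib}
\begin{enumerate}
\item[(a)] All $\lambda_b$ have the same elliptic polar part, and the map $b\mapsto c_b$ is finite and injective.
\item[(b)] For $b\in B^\circ$ the discriminant of $c_b$ has only simple zeros in $\C\setminus\sP$, and the monodromy group of $\lambda_b$ is $W$.
\item[(c)] For $b\in B^\circ$ and $p\in\sP$, the surface $X_{b,p}$ is a smooth Milnor fiber of type $E_7$ and $\lambda_b$ has the form (\ref{eq:pole}). As $b$ varies, the monodromy group of $\lambda'(0)$ is $W(E_7)$. Outside a subset of codimension two of $B$, the function $c_b$ has a pole at $p$.
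\end{enumerate}
\end{assn}

The {\em special points} of $b$ are the zeros of the discriminant, the points of $\sP$, and $\infty$. Let $j:U\to\CP$ be the inclusion of their complement. We regard $\Lambda$ as a local system on $U$.

From now on we consider families which are spectral of type $G$ over the $w$-line and of type $\widehat G$ over the $y$-line. Objects attached to the second fibration carry a hat. We impose two more conditions.

\begin{assn}\label{c:mon}
The rank of $\Gamma$ is $2n$. Its local monodromy around any prime divisor of $B$ is either trivial, or of the form $\gamma\mapsto\gamma\pm\langle\gamma,\delta\rangle\delta$ with $\langle\delta,\Gamma\rangle=\Z$.
\end{assn}

\begin{assn}\label{c:curves}
For $b_0\in B^\circ$ and $b_1\in B$ there is a polynomial curve $b(t)=b_0+tb_1+O(t^2)$ in $B$, along which both fibrations have the following property. For large $|t|$ the special points are the centers of disjoint coordinate discs $D_p(t)$. For every $\varepsilon>0$ there is a constant $C$ such that each point outside the discs $\varepsilon D_p(t)$ is the center of a coordinate disc $\{|\zeta|<1\}\subset U$ on which every root $\alpha'$ satisfies
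$$C^{-1}R(t)\leq|\alpha'(\lambda_{b(t)}\,dw/d\zeta)|\leq C\,R(t).$$
Here $R(t)$ is a function tending to infinity with $|t|$.
\end{assn}

\begin{lem}\label{lem:lattice}
Assume Condition \ref{c:fib}, and let $b\in B^\circ$. Then
$$\Gamma_b=H^1(\CP,j_*\Lambda)/\mathrm{torsion},\qquad\rank\Gamma_b=\nu rh-r+58\,|\sP| .$$
The intersection forms agree up to a universal sign. Integration of the $3$-form defines a map $Z:\Gamma_b\to\C$. If $\gamma$ is represented by a closed $\Lambda_\R$-valued $1$-form $\beta$ with compact support in $U$, then $Z(\gamma)=\pm\int(\lambda_b\,dw\wedge\beta)$.
\end{lem}

\begin{proof}
The part $X_U$ of $X_b$ over $U$ is a fiber bundle whose fiber is homotopic to a bouquet of $2$-spheres. Hence $H_3(X_U)=H_1(U,\Lambda)=H^1_c(U,\Lambda)$, compatibly with the intersection forms up to sign.

By Poincar\'e duality, the cokernel of $H_3(X_U)\to H_3(X_b)$ embeds in the sum of the groups $H^3_c$ of the special fibers. For a smooth Milnor fiber, $H^3_c=H_1=0$. A nodal fiber is a Milnor fiber with one vanishing sphere collapsed. Its $H^3_c$ is the cokernel of the map $\Lambda\to\Z$ given by pairing with a root, and this is zero since $r\geq2$. So $H_3(X_U)\to H_3(X_b)$ is onto.

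This map preserves intersections, so it is an isomorphism modulo the radicals. The map $H^1_c(U,\Lambda)\to H^1(\CP,j_*\Lambda)$ is also onto, and the form on its target is non-degenerate modulo torsion. This gives the first equality.

The formula for $Z$ is Fubini's theorem. Rationally, the radical is spanned by small loops around special points with monodromy-invariant coefficients. The invariant part of $\lambda_b\,dw$ is holomorphic at each special point, so $Z$ vanishes on the radical.

Finally, the local monodromy is a reflection at each finite special point and has no invariants at $\infty$. So the rank is the number of finite special points minus $r$. The discriminant grows like $w^{\nu rh}$. It has a pole of order $57$ at each point of $\sP$, since $114$ roots of $E_8$ are not orthogonal to $\alpha$. So it has $\nu rh+57|\sP|$ zeros.
\end{proof}

\section{Algebraic Nahm Transform}\label{sec:transform}

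Assume Conditions \ref{c:fib} and \ref{c:mon}. Let $\MM$ be the moduli space defined by $\sP$ and by the polar part of the $\lambda_b$. Let $\Mod_b$ be its Hitchin fiber over $c_b$, and let $\Mod^\circ$ be the union of the $\Mod_b$ for $b\in B^\circ$. The first step of the next proof is the usual abelianization \cite{Fa,DG}.

\begin{prop}\label{prop:angle}
The set $\Mod^\circ$ is connected and open in $\MM$. The map $\pi:\Mod^\circ\to B^\circ$ has a canonical Lagrangian section, and Hamiltonian flows starting from it give a symplectic isomorphism
\begin{equation}\label{eq:angle}
T^*B^\circ/C_0\,dZ(\Gamma)\xrightarrow{\ \sim\ }\Mod^\circ,
\end{equation}
where $C_0$ is a universal constant. It takes the fiberwise $-1$ to $\iota$.
\end{prop}

\begin{proof}
{\em The fibers.} The trivial bundle with field $\kappa(c_b)$ is a Higgs bundle away from $\sP$. It extends over $\sP$ by Lemma \ref{lem:local}, since torsors under a torus over $\C((u))$ are trivial. So $\Mod_b$ is not empty.

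By the same lemma its points are all locally isomorphic. Their sheaf of automorphisms $\T$ fits into the exponential sequence
$$0\longrightarrow j_*\Lambda\xrightarrow{\ 2\pi i\ }\LL\longrightarrow\T\longrightarrow0 .$$
By GAGA, $\Mod_b$ is a torsor under $H^1(\CP,\T)$. The group $H^2(\CP,j_*\Lambda)$ is the group of $W$-coinvariants of $\Lambda$, which is zero. Hodge theory on $\Sigma$ and Lemma \ref{lem:lattice} now give
$$H^1(\CP,\T)=H^1(\CP,\LL)/\Gamma_b=\Gamma_b\otimes\R/\Gamma_b .$$
This is a compact complex torus of dimension $n$. So $\Mod^\circ$ is irreducible of dimension $2n$.

The cokernel of (\ref{eq:complex}) is torsion-free, hence Serre dual to the kernel $\LL$. Therefore $\dim\MM=2n$, and $\Mod^\circ$ is open.

{\em The section.} If $\sP$ is empty we take $\kappa(c_b)$, which is fixed by $\iota$. Let now $p\in\sP$, and work over an algebraic closure of $\C(B)$. By Lemma \ref{lem:local}, the extensions of $\kappa(c_b)$ across $p$ form a torsor under
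$$\T(\!(u)\!)/\T[[u]]=\Lambda/\Z\alpha .$$
This group is the weight lattice $\Pi$ of $E_7$. The involution $\iota$ acts on the torsor, compatibly with $-1$ on $\Pi$. So the class of $\iota(l)-l$ in $\Pi/2\Pi$ does not depend on the extension $l$. It is Galois invariant, hence invariant under $W(E_7)$ by Condition \ref{c:fib}(c).

If $v\in\Pi$ has invariant class, then $(v,\alpha')\alpha'\in2\Pi$ for every root $\alpha'$ of $E_7$. No root lies in $2\Pi$, so all $(v,\alpha')$ are even and $v\in2\Pi$. It follows that some extension is fixed by $\iota$. It is unique because $\Pi$ is torsion-free, so it is defined over $\C(B)$.

In both cases we have a section over $B^\circ$ which is fixed by $\iota$. It is Lagrangian because $\iota^*\Omega=-\Omega$. With this origin $\iota$ acts by $-1$ on the fibers, since $\sigma$ inverts the centralizers.

{\em The lattice.} Represent $\gamma\in\Gamma_b$ by a form $\beta$ as in Lemma \ref{lem:lattice}. The corresponding invariant vector field on $\Mod_b$ is represented by the cocycle $(2\pi i\beta^{0,1},0)$. If $(a',\varphi')$ is any tangent vector, the component of $\varphi'$ along the centralizer of $\theta$ is the variation of $\lambda_b\,dw$. By (M1) and Lemma \ref{lem:lattice}, the contraction of $\Omega$ with our vector field is $\pm C_0\,\pi^*dZ(\gamma)$. So $C_0\,dZ(\Gamma)$ is the period lattice of the Hamiltonian flows, and (\ref{eq:angle}) is the Arnold--Liouville isomorphism.
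\end{proof}

\begin{defn}\label{def:main}
The {\em main component} $\Mod$ is the connected component of $\MM$ which contains $\Mod^\circ$. The left-hand side of (\ref{eq:angle}) does not depend on the choice of fibration. The resulting symplectic isomorphism
$$\Nahm:\Mod^\circ\longrightarrow\Modt^\circ$$
is the {\em Nahm transform}.
\end{defn}

The transform commutes with $\iota$, and exchanging the two fibrations gives its inverse. It is algebraic, being an analytic isomorphism of abelian schemes \cite[4.4.3]{De}.

By Condition \ref{c:fib}(a), $B$ is the normalization of its image under $b\mapsto c_b$. So $\pi$ extends to a morphism $\Mod\to B$. Let $B'\subset B$ be the largest open set over which both $\pi$ and $\widehat\pi$ are proper. By Lemma \ref{lem:proper} and Condition \ref{c:fib}(c), its complement has codimension at least two.

\begin{prop}\label{prop:neron}
Let $D\subset B$ be a prime divisor. Over a general point of $D$ the fibers of $\pi$ and $\widehat\pi$ are reduced and irreducible. Over a neighborhood of such a point, $\Nahm$ is an isomorphism between the complements of subsets of codimension at least two.
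\end{prop}

\begin{proof}
Work over the strict henselization of $\O_{B,D}$, with uniformizer $\varpi$. Let $N$ be the N\'eron model of the generic fiber \cite{BLR}. By Condition \ref{c:mon} the monodromy $T$ is unipotent, so $N$ is semi-abelian. Its group of components is the torsion of $\Gamma/(T-1)\Gamma$, which is zero by the same condition.

The space $\Mod$ is regular and proper over our base. Its relative canonical bundle has a nowhere vanishing section $\eta$, obtained from $\Omega^n$. The N\'eron property gives a birational morphism $\Mod^{sm}\to N$ from the smooth locus of $\pi$. A generator of the invariant $n$-forms of $N$ pulls back to $\varpi^a\eta$, up to a unit.

Every section of $N$ lifts to $\Mod$, and it lies in $\Mod^{sm}$ because $\Mod$ is regular. So some component of the special fiber of $\Mod^{sm}$ dominates that of $N$. The morphism is generically \'etale along this component, whence $a=0$. Therefore the morphism is \'etale everywhere, and is an open immersion. In particular the special fiber of $\Mod$ has exactly one component of multiplicity one.

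Consider a component of multiplicity $e$. Adjoin $\varpi^{1/e}$ and normalize. The component becomes generically smooth over the new base, and $\eta$ acquires a pole of order $e-1$ along it. But $N$ is semi-abelian, so $\eta$ still generates the invariant forms of the new N\'eron model. By the N\'eron property it is regular along our component. Hence $e=1$.

The same holds for $\Modt$, with the same $N$. Both statements follow.
\end{proof}

\section{Examples}\label{sec:examples}

We check Conditions \ref{c:fib}--\ref{c:curves} for two families. In each of them it is enough to treat the fibration over the $w$-line.

\begin{lem}\label{lem:generic}
Suppose that for each $w\notin\sP$ the elements of $B$ provide the affine linear functions of $x,y,z$ required in Lemma \ref{lem:morse}. Then for general $b$ the discriminant of $c_b$ has only simple zeros in $\C\setminus\sP$. If there is at least one zero, the monodromy group is $W$.
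\end{lem}

\begin{proof}
For fixed $w$, the $b$ for which $X_{b,w}$ is worse than one-nodal have codimension at least two. So for general $b$ there is no such $w$. Also $X_b$ is smooth for general $b$, since $1\in B$. Hence $c_b$ is transversal to the discriminant.

When both $b$ and $w$ vary, the monodromy group is $W$, because for fixed $w$ the family contains all level sets of a Morsification of $F_0$. The monodromy group for a fixed general $b$ is a normal subgroup of it. It contains a reflection, and all reflections are conjugate.
\end{proof}

\subsection{One pole}\label{ssec:one}
Let $F$ and $\tau$ be as in Theorem \ref{thm:one}, and put $H=F+\tau$. Let $B$ be a graded complement of the Jacobian ideal of $F$ in the polynomials of degree less than $1-d$. Take $\sP=\emptyset$.

\begin{prop}\label{prop:one}
This family satisfies Conditions \ref{c:fib}--\ref{c:curves}. Moreover $B'=B$ and $\Mod=\MM$.
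\end{prop}

\begin{proof}
{\em Condition \ref{c:fib}.} The fibers are lower order deformations of $F_0=F|_{w=0}$. The surface $F(x,y,z,1)=0$ is smooth, by Euler's relation. So $\lambda_b$ has order $\nu=1/(hq_w)$. Note that $d=q_w+1/h$.

Give weight $1-e$ to the coefficient of a monomial of degree $e$, and weight $d_i/h-kq_w$ to the coefficient of $w^k$ in the $i$-th invariant. The map $\Phi$ from lower order deformations of $F$ to the coefficients of their invariants is then weighted homogeneous.

Its differential at the origin extends to a $\C[w]$-linear map, from the polynomials of degree less than $1$ in $x,y,z$ to $\C[w]^r$. This map is onto modulo $w$ by Subsection \ref{ssec:periods}, so it is onto by the graded Nakayama lemma. In total degree less than $1$ it kills the ideal $I=(\partial_xF,\partial_yF,\partial_zF)$, because vector fields of negative degree preserve $dx\,dy\,dz$. The quotient by $I$ is a free $\C[w]$-module with generators of degrees $1-d_i/h$. So $d\Phi$ is an isomorphism on this quotient in each degree less than $1$. The quotient agrees with the Jacobian ring in degrees up to $1-d$, since $\partial_wF$ has degree $1-q_w>1-d$.

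The leading term of $\lambda_b$ is regular. So two functions $c(w)$ with this leading term have the same polar part exactly when their $i$-th components differ only in terms $w^k$ with $k<\nu(d_i-1)-1$. These are the coefficients of weight greater than $d$. By Condition \ref{c:F} no coefficient has weight exactly $d$, which says that the polar part is elliptic.

The coefficients of $b$ have weight greater than $d$, so the polar part does not depend on $b$. For fixed $\tau$, the map $b\mapsto c_b$ is triangular with respect to the weights, and its diagonal part $d\Phi$ is invertible. Hence it is an isomorphism from $B$ onto the space of {\em all} polynomial maps $c(w)$ with the given polar part. This proves (a).

The Jacobian ideal lives in degrees at least $\frac12$. So $B$ contains $1$ and all variables of weight less than $\frac12$, by Condition \ref{c:F}. The quadratic parts of $F$ and $F_0$ are non-degenerate in the remaining variables, since both singularities are isolated. Thus (b) follows from Lemma \ref{lem:generic}.

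{\em Condition \ref{c:mon}.} By Lemma \ref{lem:lattice} the rank of $\Gamma$ is $r(1/q_w-1)$, which is the Milnor number of $F$. The grading of the Jacobian ring is symmetric about $1-d$, so this number is $2n$. The smooth $X_b$ are Milnor fibers of $F$, and $\Gamma$ is the Milnor lattice.

By Lemma \ref{lem:morse}, in codimension one a singular $X_b$ has a single node. The monodromy is given by the Picard--Lefschetz formula. For a singularity which is not Morse, all vanishing cycles are conjugate up to sign, and two of them have intersection number $1$ \cite[\S3]{AGV}. So $\langle\delta,\Gamma\rangle=\Z$.

{\em Condition \ref{c:curves}.} Choose an integer $k$ which clears the denominators of the weights and has $kd\geq2$. Take a general $b_\infty\in B$. Let $t\cdot b_\infty$ be obtained by multiplying its monomials of degree $e$ by $t^{k(1-e)}$, and put
$$b(t)=b_0+tb_1+t\cdot b_\infty .$$
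Replace each variable $v$ by $t^{kq_v}v$ and divide the equation by $t^k$. This divides $\lambda\,dw$ by $t^{kd}$. The new equation converges to $F+b_\infty=0$, and its leading term at infinity is constant. By (b) for $\tau=0$, the special points converge to distinct points. Discs of fixed radius around them in the new coordinate satisfy the condition with $R(t)=|t|^{kd}$, by compactness.

{\em The last statement.} We have $B'=B$ by Lemma \ref{lem:proper}, and the whole of $\MM$ maps to $B$. By the product formula and the dimension theorem for affine Springer fibers (\cite{KL}, \cite[3.7 and 4.15]{Ngo}), each Hitchin fiber has the dimension of the group of torsors under the regular centralizer. The Lie algebra of that group scheme is a vector bundle independent of $b$. So all fibers have dimension $n$. Every component of $\MM$ has dimension $2n$, so it dominates $B$ and meets $\Mod^\circ$.
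\end{proof}

For the polynomials in the table, the second half of Condition \ref{c:F} is read off from the weights. By the proof above, the first half says that no $\nu(d_i-1)$ is an integer, and this is read off from the exponents.

\subsection{Five poles}\label{ssec:five}
Let $P,Q$ be monic quintics with simple roots. Consider the family
\begin{equation}\label{eq:five}
z^2=x^3+P(w)Q(y)+x\sum_{j,k=0}^3f_{jk}\,y^jw^k+\sum_{j,k=0}^4g_{jk}\,y^jw^k .
\end{equation}
Here $b=(f_{jk},g_{jk})$, so $n=41$. Exchanging $y$ and $w$ exchanges $P$ and $Q$. Let $\sP$ be the set of roots of $P$. Denote by $f_j(w)$ and $g_j(w)$ the coefficients of $xy^j$ and $y^j$ on the right-hand side; thus $g_5=P$.

\begin{prop}\label{prop:five}
This family satisfies Conditions \ref{c:fib}--\ref{c:curves}, with $G=\widehat G=E_8$. The polar part over the $w$-line is $w^{-5/6}\lambda_Q$. The function $c_b$ has a pole at $p\in\sP$ unless $f_3(p)=g_4(p)=0$.
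\end{prop}

\begin{proof}
{\em Condition \ref{c:fib}.} Replacing $(x,y,z)$ by $(P^2x,Py,P^3z)$ preserves the $2$-form on the fibers. It turns (\ref{eq:five}) into
$$z^2=x^3+y^5+x\sum_{j\leq3}f_jP^{j-4}y^j+\sum_{j\leq4}g_jP^{j-6}y^j,$$
which is a family of type $E_8$.

Rescaling $x$ by $w^{5/3}$ and $z$ by $w^{5/2}$ in (\ref{eq:five}) gives $z^2=x^3+Q(y)+O(w^{-1/3})$. Therefore $\lambda_b=w^{-5/6}\lambda_Q+O(w^{-7/6})$. This polar part is elliptic, since the exponents of $E_8$ are prime to $6$.

Coordinates on $\ft/W$ are given by the coefficients which remain after removing $y^4$, by the shift $y\mapsto y-g_4/5P^2$. At $p\in\sP$, the new coefficients of $y^3$ and $y^2$ have poles of order at most $4$ and $6$. The terms of these orders are fixed non-zero multiples of $g_4(p)^2$ and $g_4(p)^3$. Hence the five values $g_4(p)$ are determined by $c_b$, and are integral over its coefficients. They determine $g_4$ linearly, and undoing the shift recovers $b$. This proves (a). It also shows that $c_b$ has a pole at $p$ if $g_4(p)\neq0$.

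By homogeneity, $(\lambda_b,\lambda_b)$ is a non-zero constant multiple of $f_3/P$. So $c_b$ also has a pole at $p$ if $f_3(p)\neq0$.

The surface $X_{b,p}$ is $z^2=x^3+f(y)x+g(y)$, where $f$ is an arbitrary cubic and $g$ an arbitrary quartic. For general $b$ it is a smooth Milnor fiber of type $E_7$, and its monodromy group is $W(E_7)$. Its compact cycles persist in the nearby fibers. They give a sublattice $E_7\subset\Lambda$ on which $\lambda_b$ is holomorphic at $p$, with non-zero values on the roots. The orthogonal complement is spanned by a root $\alpha$. Since $(\lambda_b,\lambda_b)$ has a simple pole, so has $(\lambda_b,\alpha)^2$. This is (\ref{eq:pole}), and (c) follows. The discriminant has $5\cdot57-200=85$ zeros, and (b) follows from Lemma \ref{lem:generic}.

{\em Condition \ref{c:mon}.} By Lemma \ref{lem:lattice} the rank of $\Gamma$ is $-200-8+290=82$.

Compactify $X_b$ as a Weierstrass fibration over $\CP\times\CP$, with coefficients in $\O(4,4)$ and $\O(6,6)$. Put $u=1/y$ and $v=1/w$. Along $u=0$, for finite $w$, the equation is
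$$z^2=x^3+u\bigl(P(w)+xf_3(w)+O(u)\bigr).$$
At $u=v=0$ it is $z^2=x^3+uv\bigl(1+O(x,u,v)\bigr)$. So for every $b$ the boundary contains exactly eleven singular points. Near each of them the family, together with its boundary, is analytically a product of $B$ with $z^2=x^3+uv$. Hence the local monodromy of $\Gamma$ is trivial where $X_b$ is smooth, and is given by the Picard--Lefschetz formula where $X_b$ has one node.

The space $B$ contains $1,x,y,w$. So the $b$ for which $X_b$ is singular at a given point of $\{z=0\}$ form an affine subspace of codimension $4$. Consequently the singular members form an irreducible set, and by Lemma \ref{lem:morse} they have one node in codimension one.

We can choose $b$ so that $X_b$ has an $A_2$ singularity, since the coefficients of $x$ and $1$ in (\ref{eq:five}) have arbitrary $3$-jets at a point. Our family deforms this singularity versally. Its two vanishing cycles have intersection number $\pm1$, so $\langle\delta,\Gamma\rangle=\Z$.

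{\em Condition \ref{c:curves}.} Take a general $b_\infty$. Let $t\cdot b_\infty$ be obtained by multiplying $f_{jk}$ by $t^{20-6\max(j,k)}$ and $g_{jk}$ by $t^{30-6\max(j,k)}$. Put $b(t)=b_0+tb_1+t\cdot b_\infty$. This rule is symmetric in $y$ and $w$. Replace $x,z$ by $t^{10}x,t^{15}z$ and divide the equation by $t^{30}$. We cover the $w$-line by three regions, depending on a large constant $R_0$.
\begin{itemize}
\item For $R_0\leq|w|\leq|t|^6/R_0$, replace $y$ by $t^6y/w$. The term with indices $j,k$ carries the factor $w^{k-j}$ if $k\leq j$, and $(w/t^6)^{k-j}$ if $k>j$. Up to an error $O(1/R_0+1/|t|)$, the fiber is the fixed smooth surface
$$z^2=x^3+y^5+x\sum f_{jj}y^j+\sum g_{jj}y^j.$$
So $w\lambda/t$ is uniformly close to a fixed regular element. We fix $R_0$ so that this region contains no special point.
\item For $|w|\leq2R_0$, replace $y$ by $t^6y$. The equation converges to (\ref{eq:five}), with $Q$ replaced by $y^5$ and with only the terms $k\leq j$.
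\item For $|w|\geq|t|^6/2R_0$, replace $w$ by $t^6w$. The equation converges to (\ref{eq:five}), with $P$ replaced by $w^5$ and with only the terms $j\leq k$.
\end{itemize}
In the last two regions $\lambda\,dw/t$ converges to the period form of the limit. Both limits have free coefficients of $1$, $x$ and $yw$, and the first has also a free coefficient of $y$. So their discriminants have simple zeros, by Lemma \ref{lem:generic}. The first limit has the form (\ref{eq:pole}) at $\sP$, by the argument given above, and the second has leading term $\lambda_Q$ at infinity.

Hence the special points converge to distinct points in these two regions, and we take discs of fixed radius around them. The required estimate, with $R(t)=|t|$, holds there by compactness. In the first region it holds with $\zeta$ a fixed multiple of $\log w$, up to translation.
\end{proof}

\section{The Map on Moduli Spaces}\label{sec:moduli}

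Assume Conditions \ref{c:fib}--\ref{c:curves}. We identify $\Mod^\circ$ with $\Modt^\circ$ by $\Nahm$. This manifold now has two hyper-K\"ahler metrics with the same holomorphic symplectic form $\Omega$. Denote their K\"ahler forms by $\omega$ and $\ot$.

A vector tangent to $\Mod_b$ has a unique representative $\beta$ which is an equivariant antiholomorphic $\ft$-valued form on $\Sigma$. Let $\omega_0$ be the flat K\"ahler form on $\Mod_b$ given by the $L^2$ norm of $\beta$, computed with the standard norm $|\cdot|_0$ of $\ft$. On $\Gamma_b\otimes\R$ it is a universal multiple of the intersection form. By Lemma \ref{lem:lattice} it is therefore the same for the two fibrations, and the next two lemmas apply to $\ot$ as well as to $\omega$.

\begin{lem}\label{lem:class}
For $b\in B^\circ$, the restriction of $\omega$ to $\Mod_b$ is cohomologous to $\omega_0$.
\end{lem}

\begin{proof}
Let $K\subset U$ be the complement of small open discs around the special points. Lift a basis of $\Gamma_b$ to integral closed $1$-forms supported in $K$, and let $V$ be their real span.

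Take a point of $\Mod_b$. Change its harmonic metric on a compact subset of $U$, so that over $K$ the compact form of the centralizer of $\theta$ is unitary. This gives a configuration $(A,\theta)\in\A$. For $\beta\in V$ the configurations $x_\beta=(A+2\pi i\beta,\theta)$ run through $\Mod_b=V/\Gamma_b$. The pull-back of $\omega_\A$ by $\beta\mapsto x_\beta$ is $\omega_0$.

For $\gamma\in\Gamma_b$ we have $x_{\beta+\gamma}=g_\gamma x_\beta$, where $g_\gamma=\exp(\pm2\pi i\int\gamma)$ is a unitary gauge transformation independent of $\beta$. Let $e^{S_\beta}x_\beta$ be the solution given by (M2). By uniqueness, the map $(\beta,a)\mapsto e^{aS_\beta}x_\beta$ from $V\times[0,1]$ to $\A$ is equivariant for the $g_\gamma$. So the pull-back of $\omega_\A$ descends to a closed form on $\Mod_b\times[0,1]$. It restricts to $\omega_0$ at one end and to $\omega$ at the other.
\end{proof}

The following is a weak form of the asymptotic decoupling of Hitchin's equations; compare \cite{Mo}.

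\begin{lem}\label{lem:bound}
Along a curve as in Condition \ref{c:curves}, we have $\omega\leq(1+o(1))\,\omega_0$ on $\Mod_{b(t)}$ as $t\to\infty$, uniformly on the fiber.
\end{lem}

\begin{proof}
Fix $\varepsilon>0$. Take a point outside the discs $\varepsilon D_p$, with its coordinate $\zeta$. Write $\theta\,dw=\xi\,d\zeta$, let $\mu$ be the eigenvalue of $\xi$, and put $L=|\mu(0)|_0^2$. Simpson's inequality \cite[Section 2]{Si} for the harmonic metric reads
$$\Delta\log|\xi|^2\geq c\,\bigl(|\xi|^2-|\mu|_0^2\bigr)^2/|\xi|^2,$$
where $c>0$ depends only on $G$.

Let $\delta>0$. The function $\mu/R(t)$ is holomorphic and bounded, and $L$ is comparable to $R(t)^2$. So $|\mu|_0^2\leq(1+\delta)L$ on a disc $|\zeta|<a$, where $a$ does not depend on $t$ or on the point. Wherever $|\xi|^2\geq(1+\delta)^2L$ in this disc, we get $\Delta\log|\xi|^2\geq c_\delta|\xi|^2$. For large $|t|$ the function
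$$\Psi=(1+\delta)^2L\,\bigl(1-|\zeta|^2/a^2\bigr)^{-2}$$
satisfies $\Delta\log\Psi\leq c_\delta\Psi$. The maximum principle gives $|\xi|^2\leq\Psi$.

Thus $|\xi|/|\mu|_0\to1$ at our point. In unitary frames, every limit point of $\xi/R(t)$ is therefore a normal regular semisimple element. On the centralizer of such an element the two norms agree. We conclude that
\begin{equation}\label{eq:decouple}
|v|\leq(1+o(1))\,|v|_0
\end{equation}
for all $v$ in the centralizer of $\theta$, uniformly outside the discs $\varepsilon D_p$.

Now let $\beta$ be the antiholomorphic representative of a vertical tangent vector. Over $D_p$, write $\beta=\bar\partial\phi_p$, where $\phi_p$ is antiholomorphic on $\Sigma$ and vanishes over $p$. Let $\vartheta_p$ be a standard cut-off function, equal to $1$ on $\varepsilon D_p$ and supported in $2\varepsilon D_p$. The form
$$\beta'=\beta-\sum_p\bar\partial(\vartheta_p\phi_p)$$
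represents the same vector and vanishes on the discs $\varepsilon D_p$. Cauchy's estimates on $\Sigma$ give $\|\beta'-\beta\|_0\leq C\varepsilon^{1/e}\|\beta\|_0$. Here $e$ is the largest ramification index, and $C$ is independent of $t$ and $\varepsilon$.

By (M1) and (\ref{eq:decouple}), applied to the cocycle $(\beta',0)$, the norm of the vector is at most $(1+o(1))(1+C\varepsilon^{1/e})\|\beta\|_0$. Since $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

Let $V\subset B^\circ$ be a small ball and $Y=\pi^{-1}(V)$. Denote the sheaf of pluriharmonic functions by $\mathcal{PH}$, and consider the exact sequence
\begin{equation}\label{eq:ph}
H^1(Y,\O)\longrightarrow H^1(Y,\mathcal{PH})\longrightarrow H^2(Y,\R).
\end{equation}
The form $\ot-\omega$ has a class in the middle group, whose image on the right is zero by Lemma \ref{lem:class}. This class is $\iota$-invariant, while $\iota$ acts by $-1$ on $H^1(Y,\O)$. So the class is zero, and $\ot=\omega+\ddb\phi$ on $Y$. Aubin's functional on the fibers,
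$$J(b)=\int_{\Mod_b}\phi\,\omega^n-\frac1{n+1}\sum_{k=0}^n\int_{\Mod_b}\phi\,\omega^k\wedge\ot^{n-k},$$
does not depend on the choice of $\phi$. It is a smooth function on $B^\circ$.

For $v\in T_bB$, let $\tilde v$ and $\hat v$ be its lifts orthogonal to the fiber for $\omega$ and for $\ot$. Let $\eta$ be the holomorphic $1$-form on $\Mod_b$ obtained by contracting $\Omega$ with either lift. On a hyper-K\"ahler manifold, $\Omega$ is an isometry from vectors to covectors up to a universal factor, which we absorb into $\eta$. The orthogonal complement of a Lagrangian subspace is Lagrangian. Therefore
\begin{equation}\label{eq:hk}
|\tilde v|_\omega=|\eta|_\omega,\qquad|\hat v|_{\ot}=|\eta|_{\ot}.
\end{equation}

\begin{prop}\label{prop:psh}
At each point of $\Mod_b$, let $a_1,\dots,a_n$ be the eigenvalues of $\ot$ with respect to $\omega$ along the fiber. Let $\eta_j$ be the components of $\eta$ in an $\omega$-unitary eigenbasis. Then
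$$\partial_v\bar\partial_vJ=\int_{\Mod_b}\Bigl(\sum_j\frac{(a_j-1)^2}{a_j}\,|\eta_j|^2+|\tilde v-\hat v|^2_{\ot}\Bigr)\,\omega^n .$$
In particular, $J$ is plurisubharmonic.
\end{prop}

\begin{proof}
Integration over the fibers commutes with $\ddb$, so
$$\ddb J=\pi_*\bigl(\ot\wedge\omega^n-\omega^{n+1}\bigr)-\frac1{n+1}\,\pi_*\bigl(\ot^{n+1}-\omega^{n+1}\bigr).$$
We evaluate each term on $v$. The number
$$I_\eta=\int|\eta|^2_\omega\,\omega^n=n\int i\eta\wedge\bar\eta\wedge\omega^{n-1}$$
depends only on the class of $\omega$ on the fiber, because $\eta$ is closed. By (\ref{eq:hk}), both $\pi_*\omega^{n+1}$ and $\pi_*\ot^{n+1}$ take the value $(n+1)I_\eta$.

Next, $|\tilde v|^2_{\ot}=|\eta|^2_{\ot}+|\tilde v-\hat v|^2_{\ot}$. Using the $\omega$-orthogonal splitting, we find that $\pi_*(\ot\wedge\omega^n)$ takes the value
$$\int\Bigl(\sum_j|\eta_j|^2\Bigl(\frac1{a_j}+a_j+\sum_{k\neq j}a_k\Bigr)+|\tilde v-\hat v|^2_{\ot}\Bigr)\,\omega^n .$$
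The terms with $k\neq j$ contribute
$$n(n-1)\int i\eta\wedge\bar\eta\wedge\ot\wedge\omega^{n-2}=(n-1)I_\eta .$$
Subtracting $(n+1)I_\eta$ leaves the stated formula.
\end{proof}

\begin{lem}\label{lem:extend}
$J$ extends to a plurisubharmonic function on $B$.
\end{lem}

\begin{proof}
Plurisubharmonic functions extend across analytic subsets of codimension two. So it is enough to show that $J$ is bounded near a general point of each prime divisor $D\subset B\setminus B^\circ$.

Let $V$ be a small polydisc around such a point, and put $Y=\pi^{-1}(V)$ and $\widehat Y=\widehat\pi^{-1}(V)$. By Proposition \ref{prop:neron} these agree outside subsets of codimension two. So $\ot$ extends to a closed positive current on $Y$. We show that the class of $\ot-\omega$ in (\ref{eq:ph}) again vanishes.

The divisor $\pi^{-1}(D)$ in $Y$ is irreducible and principal. So $H^2(Y,\R)$ injects into the cohomology of its complement, which is homotopic to a torus bundle over a circle. There, $\iota$ acts by $-1$ on the classes of degree two which vanish on the fiber. Hence the image of our class in $H^2(Y,\R)$ is zero.

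The fibers over $D$ are reduced and connected, so $R^1\pi_*\O$ has no torsion on $V$. Therefore $\iota$ acts by $-1$ on $H^1(Y,\O)=H^0(V,R^1\pi_*\O)$, and our class is zero.

Thus $\ot=\omega+\ddb\phi$ on $Y$. Locally, $\phi$ is the sum of a plurisubharmonic function and a smooth one, so it is locally bounded above. On $\widehat Y$ the function $-\phi$ has the same form outside a subset of codimension two, so it is also locally bounded above. By properness $\phi$ is bounded over a smaller polydisc, and so is $J$.
\end{proof}

\begin{thm}\label{thm:main}
Under Conditions \ref{c:fib}--\ref{c:curves}, the Nahm transform extends to an isomorphism $\pi^{-1}(B')\to\widehat\pi^{-1}(B')$, which is a hyper-K\"ahler isometry.
\end{thm}

\begin{proof}
Let $b(t)$ be a curve as in Condition \ref{c:curves}. On $\Mod_{b(t)}$ we have $\omega,\ot\leq(1+\varepsilon(t))\,\omega_0$ with $\varepsilon(t)\to0$, by Lemma \ref{lem:bound}. The traces of $\omega$ and $\ot$ with respect to $\omega_0$ lie between $0$ and $n(1+\varepsilon(t))$. By Lemma \ref{lem:class} both have mean value $n$. The volume of the fiber is constant, so
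$$\|\Delta_{\omega_0}\phi\|^2_{L^2}=O(\varepsilon(t)).$$

By the norm estimates for a polarized variation of Hodge structure of weight one \cite{Sch}, every non-zero vector of the dual lattice of $\Gamma_{b(t)}$ has squared length at least $c/\log|t|$. So the first eigenvalue of the flat torus $\Mod_{b(t)}$ is at least $c'/\log|t|$. Integration by parts now gives
$$0\leq J(b(t))\leq\int\phi\,(\omega^n-\ot^n)\leq C\,\|d\phi\|^2_{L^2}\leq C'\varepsilon(t)\log|t| .$$

By Lemma \ref{lem:extend}, $J(b(t))$ is subharmonic on $\C$. It is $o(\log|t|)$, so it is constant. At $t=0$ this shows that the integral in Proposition \ref{prop:psh} vanishes for $b=b_0$ and $v=b_1$. Both are arbitrary, and $\eta$ runs through all holomorphic $1$-forms on the fiber. Hence all $a_j$ equal $1$, and $\tilde v=\hat v$ for every $v$. Together with (\ref{eq:hk}), this gives $\omega=\ot$ on $\Mod^\circ$.

It remains to extend the map, which we do by a standard argument for K\"ahler manifolds. Over $B'$, let $\mathcal G$ be the closure of the graph of $\Nahm$. Its two projections are proper and birational. The pull-backs of $\omega$ and $\ot$ to a resolution of $\mathcal G$ agree, by continuity. So a compact curve in $\mathcal G$ which is contracted by one projection is also contracted by the other, which is impossible. Both projections are therefore finite and birational onto smooth spaces, hence isomorphisms. The extended map preserves $\omega$ and $\Omega$ by continuity.
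\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:one} and \ref{thm:five}]
Theorem \ref{thm:one} follows from Proposition \ref{prop:one} and Theorem \ref{thm:main}.

For Theorem \ref{thm:five} we use Proposition \ref{prop:five} instead. By Lemma \ref{lem:proper}, the set $B'$ contains the complement of the five subspaces $f_3(p)=g_4(p)=0$ and of the five analogous subspaces given by the roots of $Q$. Removing a proper analytic subset from a connected K\"ahler manifold does not change its distance function. So the isometry extends to the metric completions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:springer}]
Take $\tau=0$. The argument follows \cite{BBMY}. For $b=0$, the centralizer of the Higgs field is a constant torus on the affine $s$-line. An equivariant torsor under it, trivialized at $s=0$, has a unique compatible trivialization. So every point of $\pi^{-1}(0)$ is uniquely isomorphic to the Kostant Higgs bundle away from $w=0$.

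Gluing at $w=0$ therefore gives a bijective morphism from the affine Springer fiber of $\gamma_w$ to $\pi^{-1}(0)$. Since $\gamma_w$ is elliptic, the affine Springer fiber is projective \cite{KL}, and the morphism is a homeomorphism. The same holds for $\gamma_y$, and $\Nahm$ identifies $\pi^{-1}(0)$ with $\widehat\pi^{-1}(0)$.
\end{proof}

\begin{thebibliography}{BBMY}

\bibitem[AGV]{AGV} V.~I. Arnold, S.~M. Gusein-Zade and A.~N. Varchenko. {\em Singularities of differentiable maps, II}. Birkh\"auser, 1988.

\bibitem[AS]{AS} K.~Aker and Sz.~Szab\'o. Algebraic Nahm transform for parabolic Higgs bundles on $\CP$. {\em Geom. Topol.}, 18:2487--2545, 2014.

\bibitem[BB]{BB} O.~Biquard and P.~Boalch. Wild non-abelian Hodge theory on curves. {\em Compos. Math.}, 140:179--204, 2004.

\bibitem[BBMY]{BBMY} R.~Bezrukavnikov, P.~Boixeda Alvarez, M.~McBreen and Z.~Yun. Non-abelian Hodge moduli spaces and homogeneous affine Springer fibers. arXiv:2209.14695.

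\bibitem[Bi]{Bi} O.~Biquard. Fibr\'es de Higgs et connexions int\'egrables: le cas logarithmique (diviseur lisse). {\em Ann. Sci. \'Ecole Norm. Sup.}, 30:41--96, 1997.

\bibitem[BLR]{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud. {\em N\'eron models}. Springer, 1990.

\bibitem[Bo]{Bo} P.~Boalch. Wild character varieties, meromorphic Hitchin systems and Dynkin diagrams. arXiv:1703.10376.

\bibitem[CD]{CD} G.~Curio and R.~Donagi. Moduli in $N=1$ heterotic/F-theory duality. arXiv:hep-th/9801057.

\bibitem[CNV]{CNV} S.~Cecotti, A.~Neitzke and C.~Vafa. R-twisting and 4d/2d correspondences. arXiv:1006.3435.

\bibitem[DDP]{DDP} D.-E. Diaconescu, R.~Donagi and T.~Pantev. Intermediate Jacobians and ADE Hitchin systems. arXiv:hep-th/0607159.

\bibitem[De]{De} P.~Deligne. Th\'eorie de Hodge, II. {\em Publ. Math. IH\'ES}, 40:5--57, 1971.

\bibitem[DG]{DG} R.~Donagi and D.~Gaitsgory. The gerbe of Higgs bundles. {\em Transform. Groups}, 7:109--153, 2002.

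\bibitem[Dou]{Dou} J.~Dou\c{c}ot. Fourier transform of irregular connections on $\CP$ and classification of Argyres--Douglas theories. arXiv:2603.15942.

\bibitem[Fa]{Fa} G.~Faltings. Stable $G$-bundles and projective connections. {\em J. Algebraic Geom.}, 2:507--568, 1993.

\bibitem[Ha]{Ha} J.~Harnad. Dual isomonodromic deformations and moment maps to loop algebras. {\em Comm. Math. Phys.}, 166:337--365, 1994.

\bibitem[Hi]{Hi} N.~Hitchin. Lie groups and Teichm\"uller space. {\em Topology}, 31:449--473, 1992.

\bibitem[HS]{HS} P.~Huang and H.~Sun. Filtered Stokes $G$-local systems in nonabelian Hodge theory on curves. arXiv:2404.13553.

\bibitem[KL]{KL} D.~Kazhdan and G.~Lusztig. Fixed point varieties on affine flag manifolds. {\em Israel J. Math.}, 62:129--168, 1988.

\bibitem[LL]{LL} J.~C. Lee and S.~Lee. Semi-polarized meromorphic Hitchin and Calabi--Yau integrable systems. arXiv:2010.15812.

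\bibitem[Lo]{Lo} E.~Looijenga. A period mapping for certain semi-universal deformations. {\em Compos. Math.}, 30:299--316, 1975.

\bibitem[Ma]{Ma} E.~Markman. Spectral curves and integrable systems. {\em Compos. Math.}, 93:255--290, 1994.

\bibitem[Mo]{Mo} T.~Mochizuki. Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces. {\em J. Topol.}, 9:1021--1073, 2016.

\bibitem[MV]{MV} D.~Morrison and C.~Vafa. Compactifications of F-theory on Calabi--Yau threefolds, I. {\em Nuclear Phys. B}, 473:74--92, 1996.

\bibitem[Ng\^o]{Ngo} B.~C. Ng\^o. Le lemme fondamental pour les alg\`ebres de Lie. {\em Publ. Math. IH\'ES}, 111:1--169, 2010.

\bibitem[Ni]{Ni} N.~Nitsure. Moduli space of semistable pairs on a curve. {\em Proc. London Math. Soc.}, 62:275--300, 1991.

\bibitem[Sch]{Sch} W.~Schmid. Variation of Hodge structure: the singularities of the period mapping. {\em Invent. Math.}, 22:211--319, 1973.

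\bibitem[Si]{Si} C.~Simpson. Harmonic bundles on noncompact curves. {\em J. Amer. Math. Soc.}, 3:713--770, 1990.

\bibitem[Sl]{Sl} P.~Slodowy. {\em Simple singularities and simple algebraic groups}. Lecture Notes in Math. 815, Springer, 1980.

\bibitem[Sz]{Sz} Sz.~Szab\'o. Nahm transform for integrable connections on the Riemann sphere. {\em M\'em. Soc. Math. Fr.}, 110, 2007.

\bibitem[WX]{WX} Y.~Wang and D.~Xie. Classification of Argyres--Douglas theories from M5 branes. arXiv:1509.00847.

\bibitem[Xie]{Xie} D.~Xie. On the representation theory of non-admissible $W$-algebras: Part I. arXiv:2606.16714.

\end{thebibliography}

\end{document}
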